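# The top Fourier coefficients of an arbitrary automorphic form on GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the nilpotent orbits that support a nonzero Fourier coefficient of an arbitrary automorphic form on $\mathrm{GL}_n$ over a number field. They are given by an explicit formula in the cuspidal exponents of the form, and they coincide with the local wave-front set at each single place. It follows that every irreducible submodule of the space of automorphic forms has a unique top orbit, which we compute from its cuspidal support. We also remove all restrictions on the parameters in a theorem of Liu and Xu.

## 1. Introduction

### 1.1. Setting

Let $F$ be a number field, $\mathbb A$ its adele ring, and $\psi$ a nontrivial character of $F\backslash\mathbb A$. Put $G=G_n=\mathrm{GL}_n$, $\nu=|\det|$ and $[H]=H(F)\backslash H(\mathbb A)$. Normalized parabolic induction is written $\times$.

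Let $\mathcal A$ be the space of all automorphic forms on $G(\mathbb A)$. A *submodule* is a $(\mathfrak g,K_\infty)\times G(\mathbb A_f)$-submodule, and $V_\phi$ is the submodule generated by $\phi$. Partitions of $n$ are ordered by dominance, and ${\downarrow}\mu=\{\lambda:\lambda\le\mu\}$.

For a partition $\lambda$, choose an $\mathfrak{sl}_2$-triple $(x_+,h,x_-)$ in $\mathfrak{gl}_n(F)$ with $x_-$ of Jordan type $\lambda$. Put $N_\lambda=\exp\mathfrak g^h_{\ge2}$, $\psi_\lambda(\exp X)=\psi(\operatorname{tr}x_-X)$, and
$$\mathcal F_\lambda\phi(g)=\int_{[N_\lambda]}\phi(ug)\psi_\lambda^{-1}(u)\,du,\qquad \mathfrak p(\phi)=\{\lambda:\mathcal F_\lambda\phi\not\equiv0\}.$$
For a space $V$ of forms, put $\mathfrak p(V)=\bigcup_{\phi\in V}\mathfrak p(\phi)$. The sets of maximal elements are denoted by $\mathfrak p^m(\phi)$ and $\mathfrak p^m(V)$.

There are two local analogues.

* Let $v$ be a finite place and $W$ a smooth representation of $G(F_v)$. Then $\mathfrak p_v(W)$ is the set of $\lambda$ for which the twisted Jacquet module $W_{N_\lambda(F_v),\psi_\lambda}$ is nonzero.
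* An embedding $\iota:F\to\mathbb C$ gives a direct factor $\mathfrak g_\iota\cong\mathfrak{gl}_n(\mathbb C)$ of the complexified Lie algebra. Then $\mathfrak p_\iota(V)$ is the set of $\lambda$ whose nilpotent orbit lies in the associated variety of $\operatorname{Ann}_{U(\mathfrak g_\iota)}V$.

### 1.2. Previous results

Cusp forms have top orbit $[n]$, by Piatetski-Shapiro [PS] and Shalika [Sh]. The Speh representation $\Delta(\tau,b)$, with $\tau$ unitary cuspidal on $G_a(\mathbb A)$, has top orbit $[a^b]$, by Ginzburg [G] and Jiang–Liu [JL]. Cai [C] treated degenerate Eisenstein series in the range of convergence.

Liu and Xu [LX] considered
$$\Pi_s=\Delta(\tau_1,b_1)\nu^{s_1}\times\dots\times\Delta(\tau_r,b_r)\nu^{s_r},$$
with $\tau_i$ on $G_{a_i}(\mathbb A)$. They obtained the top orbit $[a_1^{b_1}]+\dots+[a_r^{b_r}]$ under restrictions on the differences $s_i-s_j$. Independently, Tsiokos [T] treated absolutely convergent Eisenstein series induced from discrete data. More recently, Zhang [Zh] and Ginzburg–Soudry [GS] found the top orbits of the residues when $r=2$, $\tau_1=\tau_2$ and $\operatorname{Re}(s_1-s_2)\ge0$.

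The general constraints of Gomez–Gourevitch–Sahi [GGS1, GGS2] are recalled in §2. To my knowledge, the top orbits had been determined only for particular families such as those above.

### 1.3. New results

A *letter* is an irreducible cuspidal automorphic representation $\rho$ of some $G_a(\mathbb A)$, not necessarily unitary. Put $d(\rho)=a$, and define $e(\rho)\in\mathbb R$ by requiring $\rho\nu^{-e(\rho)}$ to be unitary.

A *segment* is a word $\Delta=(\rho,\rho\nu,\dots,\rho\nu^{b-1})$. Its *centre* is $c(\Delta)=e(\rho)+(b-1)/2$. Two segments are *linked* if their union is a segment different from both.

A *multisegment* $\mathfrak m=\Delta_1+\dots+\Delta_r$ is a multiset of segments. Its *support* is the multiset of all its letters. If $\Delta_i$ consists of $b_i$ letters of degree $a_i$, put
$$\mu(\mathfrak m)=[a_1^{b_1}]+\dots+[a_r^{b_r}],\qquad\text{that is,}\qquad \mu(\mathfrak m)_j=\sum_{i:\,b_i\ge j}a_i .$$

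A word $(\rho_1,\dots,\rho_k)$ is an *exponent* of $\phi$ if $\rho_1\otimes\dots\otimes\rho_k$ occurs in the cuspidal part of the normalized constant term of $V_\phi$ along the corresponding standard parabolic subgroup (see §2.3). Let $\mathcal M(\phi)$ be the finite set of multisegments $\Delta_1+\dots+\Delta_r$ such that
$$c(\Delta_1)\ge\dots\ge c(\Delta_r)\quad\text{and the concatenation }\Delta_1\cdots\Delta_r\text{ is an exponent of }\phi .$$

**Theorem A.** *For every $\phi\in\mathcal A$, every finite place $v$ and every $\iota:F\to\mathbb C$,*
$$\mathfrak p(\phi)=\mathfrak p_v(V_\phi)=\mathfrak p_\iota(V_\phi)=\bigcup_{\mathfrak m\in\mathcal M(\phi)}{\downarrow}\mu(\mathfrak m).$$

There is no hypothesis of unitarity, irreducibility or finite length. Neither the Ramanujan conjecture nor any hypothesis on zeros of $L$-functions is assumed.

Let $S$ be a multiset of letters of total degree $n$. A form has *cuspidal support $S$* if all its exponents are arrangements of $S$. For each $j\ge1$, cut the set of letters of multiplicity at least $j$ in $S$ into maximal segments. Let $\mathfrak m_S$ be the sum of all these segments. It is the unique multisegment with support $S$ that has no linked pair.

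**Theorem B.**

1. *The sets $\mathfrak p^m(\phi)$, for $\phi\ne0$ with cuspidal support $S$, are exactly the nonempty antichains in $\{\mu(\mathfrak m):\operatorname{supp}\mathfrak m=S\}$. Every such $\phi$ has $\mathcal F_{\mu(\mathfrak m_S)}\phi\not\equiv0$.*
2. *Every irreducible submodule $\pi\subset\mathcal A$ has a cuspidal support $S$, and $\mathfrak p^m(\pi)=\{\mu(\mathfrak m_S)\}$. This is also its local top orbit at every place.*

Part 2 proves, for all irreducible submodules of $\mathcal A$, the folklore conjecture recalled in [LX, §1] that the top orbit is unique.

Now take any $s\in\mathbb C^r$. The factors of $\Pi_s$ correspond to the segments
$$\Delta_i=(\tau_i\nu^{s_i-(b_i-1)/2},\dots,\tau_i\nu^{s_i+(b_i-1)/2}).$$
Let $\mathfrak m$ be their sum, $S$ its support, and $\mu=\mu(\mathfrak m)$. Fix $z\in\mathbb R^r$ with $z_1>\dots>z_r$. Let $\mathcal E_s$ be the span of all Laurent coefficients at $t=0$ of the Eisenstein series $E(f,s+tz)$, where $f$ runs over the $K$-finite flat sections.

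**Theorem C.** *The following hold for every $s\in\mathbb C^r$.*

1. *We have $\mathfrak p^m(V)=\{\mu\}$ for $V=\mathcal E_s$, and for every submodule $V\subset\mathcal A$ isomorphic to $\Pi_s$.*
2. *Suppose no two $\Delta_i$ are linked. Then $\mathfrak p^m(\phi)=\{\mu\}$ for every nonzero $\phi$ lying in $\mathcal E_s$ or in a submodule isomorphic to a subquotient of $\Pi_s$.*
3. *Suppose two $\Delta_i$ are linked. Then every irreducible submodule of $\mathcal A$ isomorphic to a constituent of $\Pi_s$ has top orbit $\mu(\mathfrak m_S)$, and $\mu(\mathfrak m_S)<\mu$.*

Part 1 is the theorem of Liu and Xu with its assumption removed.

The proof compares the Bernstein–Zelevinsky derivatives at one place with the Fourier expansion of [PS, Sh]. Global derivatives also appear in [Zh, GS]. The idea of comparing local and global size through Fourier expansions goes back to Howe [H]. Section 5 uses a weak form of Franke's filtration [F], and §6 uses an argument of Matumoto [M]. We prove both in the form needed.

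## 2. Quoted results

### 2.1. Fourier coefficients

Let $U$ be the upper unitriangular group. For $\lambda=(\lambda_1\ge\dots\ge\lambda_l)$, divide $\{1,\dots,n\}$ into consecutive blocks of sizes $\lambda_l,\dots,\lambda_1$. Put $\theta_\lambda(u)=\psi(\sum u_{i,i+1})$, summing over those $i$ with $i$ and $i+1$ in the same block. Define
$$\mathcal W_\lambda f(g)=\int_{[U]}f(ug)\theta_\lambda^{-1}(u)\,du.$$

**(W1)** If $\mathcal W_\lambda\phi\not\equiv0$, then $\lambda\in\mathfrak p(\phi)$ [GGS1, Theorem C].

**(W2)** If $\lambda\in\mathfrak p(\phi)$, then ${\downarrow}\lambda\subset\mathfrak p(\phi)$ [GGS2, §1.2 and §8].

### 2.2. Representations of $G_n(F_v)$ for finite $v$

We use the same terminology locally, the letters now being irreducible supercuspidal representations. A *word of* a finite-length representation is a supercuspidal constituent $\rho_1\otimes\dots\otimes\rho_k$ of one of its standard normalized Jacquet modules. A *shuffle* of a multisegment is a word obtained by interleaving its segments, preserving the order within each.

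**(Z1)** For each segment $\Delta$ there is a unique irreducible representation $Z(\Delta)$ having the word $\Delta$, and it has no other word. The words of $Z(\Delta_1)\times\dots\times Z(\Delta_r)$ are the shuffles of $\sum\Delta_i$. The constituents of this product do not depend on the order of the factors. The product is irreducible if no two segments are linked. See [BZ, 2.12] and [Z, §§1–4].

**(Z2)** Order $\mathfrak m=\sum\Delta_i$ by weakly decreasing centres. Then
$$\zeta(\mathfrak m)=Z(\Delta_1)\times\dots\times Z(\Delta_r)$$
has a unique irreducible subrepresentation $Z(\mathfrak m)$. Every irreducible representation arises in this way [Z, Theorem 6.1].

Let $W^*$ be the contragredient of $W$ composed with $g\mapsto{}^tg^{-1}$. This exact duality reverses products, and by Gelfand–Kazhdan it fixes irreducible representations. Thus $Z(\mathfrak m)$ is the unique irreducible quotient of
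$$\zeta^*(\mathfrak m)=Z(\Delta_r)\times\dots\times Z(\Delta_1).$$

**(Z3)** We have $\mathfrak p_v(Z(\mathfrak m))={\downarrow}\mu(\mathfrak m)$. See [MW1, II.2], [V] and [GGS1, Theorem E].

Embed $G_j$ in the upper left corner of $G_n$. Let $R_j\subset G_j$ be the subgroup with last row $(0,\dots,0,1)$. Let $Y_j$ be its unipotent radical, with character $\psi(y)=\psi(y_{j-1,j})$.

On smooth representations of $R_j(F_v)$, let $\Phi$ be the $(Y_j,\psi)$-coinvariants and $\Psi$ the $Y_j$-coinvariants. Let $\widehat\Phi\sigma$ be the smooth induction of $\sigma\otimes\psi$ from $R_{j-1}Y_j$ to $R_j$, with no support condition. These three functors are unnormalized.

**(Z4)** The functor $\Phi$ is exact, and $\Phi\widehat\Phi\cong\mathrm{id}$ [BZ, Proposition 3.2].

**(Z5)** Let $d=\mu(\mathfrak m)_1$. Then $\Phi^{d-1}Z(\mathfrak m)\ne0$. If $d<n$, then
$$\Phi^d\zeta^*(\mathfrak m)=0,\qquad \Psi\Phi^{d-1}\zeta^*(\mathfrak m)\cong\zeta^*(\mathfrak m').$$
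Here $\mathfrak m'$ is obtained by deleting the last letter of each segment and twisting by a common power of $\nu$. In particular, $\mu(\mathfrak m')$ is $\mu(\mathfrak m)$ without its first part. See [Z, 3.5 and 8.1] and the product rule for derivatives [BZ, §4].

### 2.3. Automorphic forms

Let $P=MN$ be a standard parabolic subgroup, with $M=\prod_{i=1}^rG_{n_i}$. Write $M(\mathbb A)=A_M\times M(\mathbb A)^1$, with $A_M\cong\mathbb R_{>0}^r$ central.

For a submodule $V\subset\mathcal A$, let $V_P$ be the module of normalized constant terms
$$m\longmapsto\delta_P^{-1/2}(m)\int_{[N]}f(um)\,du\qquad(f\in V,\ m\in M(\mathbb A)).$$
The *exponents* of $V$ are the irreducible subquotients of the projections of the $V_P$ to cusp forms. Exponents of forms on a Levi subgroup are defined in the same way. By transitivity of constant terms, the exponents of $V_P$ are the exponents of $V$ along parabolic subgroups contained in $P$. A nonzero form has a finite nonempty set of exponents [MW3, I.3].

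**(A1)** *Langlands' criterion* [MW3, I.4.11]. Let $f$ be an $A_M$-invariant automorphic form on $M(\mathbb A)$. Suppose that for every exponent $w_1\cdots w_r$ of $f$, and every nonempty proper initial part $u$ of any $w_i$, we have $\sum_{\rho\in u}d(\rho)e(\rho)<0$. Then $f$ is square-integrable modulo $A_M$.

**(A2)** [MW2]. The twists of the discrete automorphic representations of general linear groups are the twisted Speh representations $\operatorname{Sp}(\Delta)$, one for each segment $\Delta$. They occur with multiplicity one. The only exponent of $\operatorname{Sp}(\Delta)$ is $\Delta$.

We write $I(\mathfrak m)$ for $\operatorname{Sp}(\Delta_1)\times\dots\times\operatorname{Sp}(\Delta_r)$, with the factors in any order.

**(A3)** [JS, I, Corollary 2.5]. If a letter $\rho$ is unramified at $v$, then $\rho_v=\chi_1\times\dots\times\chi_a$ with $|e(\chi_j)-e(\rho)|<1/2$.

**(A4)** [JS, II, Theorem 4.4]. A multiset $S$ of letters is determined by its Satake parameters $S_v$ at almost all $v$.

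Suppose that, for almost all $v$, a form $\phi$ is a generalized eigenvector of the spherical Hecke algebra with parameter $S_v$. Applying (A4) to each exponent shows that $\phi$ has cuspidal support $S$.

## 3. Two local statements

For a segment $I$, let $r_I(\mathfrak m)$ be the number of segments of $\mathfrak m$ that contain $I$. Let $d(I)$ be the degree of a letter of $I$. The numbers $r_I(\mathfrak m)$ determine $\mathfrak m$, and
$$\sum_{I\text{ of length }j}d(I)\,r_I(\mathfrak m)=\sum_i a_i\max(b_i-j+1,0)=\sum_{l\ge j}\mu(\mathfrak m)_l .$$
Hence, for local or global multisegments of the same total degree,
$$r_I(\mathfrak n)\le r_I(\mathfrak m)\text{ for all }I\quad\Longrightarrow\quad\mu(\mathfrak n)\ge\mu(\mathfrak m).\tag{1}$$
The conclusion is strict if one of the inequalities on the left is strict.

**Lemma 1.** *Let $\mathfrak m=\mathfrak m_1+\dots+\mathfrak m_r$, and assume*
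$$c(\Delta')<c(\Delta)+1\quad\text{whenever }\Delta\in\mathfrak m_i,\ \Delta'\in\mathfrak m_j,\ i\le j.\tag{2}$$
*Let $w_i$ be an arrangement of the support of $\mathfrak m_i$. Suppose that $w_1\cdots w_r$ is a shuffle of $\mathfrak n$.*

*(a) We have $\mu(\mathfrak n)\ge\mu(\mathfrak m)$.*

*(b) Suppose each $\mathfrak m_i$ is a single segment $\Delta_i$, the centres weakly decrease, and $w_t\ne\Delta_t$ for some $t$. Then $\mu(\mathfrak n)>\mu(\mathfrak m)$.*

*Proof.* (a) Fix a segment $I$, with first letter $x$ and last letter $y$. Call a segment *left* if it contains $x$ but not $y$, and *right* if it contains $y$ but not $x$. Left segments have centre at most $c(I)-\frac12$. Right segments have centre at least $c(I)+\frac12$.

By (2), there is $t\in\{0,\dots,r\}$ such that right segments occur only in the $\mathfrak m_i$ with $i\le t$, and left segments only in those with $i>t$.

Mark the occurrences of $x$ in $w_1\cdots w_t$ and of $y$ in $w_{t+1}\cdots w_r$. The number of marks is
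$$r_I(\mathfrak m_1+\dots+\mathfrak m_t)+r_I(\mathfrak m_{t+1}+\dots+\mathfrak m_r)=r_I(\mathfrak m).$$
In the shuffle, a segment of $\mathfrak n$ containing $I$ has its $x$ no later than its $y$. It therefore uses a marked position. Thus $r_I(\mathfrak n)\le r_I(\mathfrak m)$, and (1) applies.

(b) Take $I=\Delta_t$. Right segments have index less than $t$, and left segments have index greater than $t$. Mark the occurrences of $x$ before $w_t$ and of $y$ after $w_t$. There are $r_I(\mathfrak m)-1$ marks.

If a segment of $\mathfrak n$ containing $I$ used no mark, it would place all letters of $I$, in order, inside $w_t$. This would force $w_t=\Delta_t$. So $r_I(\mathfrak n)<r_I(\mathfrak m)$, and (1) is strict. ∎

Let $Z(\mathfrak n)$ be a constituent of $\zeta(\mathfrak m)$. By (Z2) and Frobenius reciprocity, the concatenation of the segments of $\mathfrak n$, with weakly decreasing centres, is a word of $Z(\mathfrak n)$. It is therefore a shuffle of $\mathfrak m$, and Lemma 1(a) gives $\mu(\mathfrak n)\le\mu(\mathfrak m)$. By (Z3) and exactness of twisted Jacquet functors,
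$$\mathfrak p_v(\zeta(\mathfrak m))={\downarrow}\mu(\mathfrak m).\tag{3}$$

The next statement isolates each maximal orbit of a representation that need not be semisimple.

**Proposition 2.** *Let $W$ have finite length, and let $\lambda$ be maximal in $\mathfrak p_v(W)$. There is a nonzero map $\zeta^*(\mathfrak m)\to W$ for some $\mathfrak m$ with $\mu(\mathfrak m)=\lambda$.*

*Proof.* By (Z3), $W$ has a constituent $Z(\mathfrak m)$ with $\mu(\mathfrak m)=\lambda$. Write $\zeta(\mathfrak m)=\operatorname{Ind}_P^G\sigma$, where $\sigma=\bigotimes Z(\Delta_i)$.

Let $J$ be the direct summand of the Jacquet module $r_P(W^*)$ with the cuspidal support of $\sigma$. It is nonzero, because $W^*$ has the same constituents as $W$ and $\sigma$ is a quotient of $r_PZ(\mathfrak m)$.

Let $\bigotimes\sigma_i$ be an irreducible quotient of $J$, and choose a word $w_i$ of each $\sigma_i$. Then $w_i$ is an arrangement of $\Delta_i$. The word $w_1\cdots w_r$ belongs to some constituent $Z(\mathfrak n)$ of $W^*$, so it is a shuffle of $\mathfrak n$.

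If some $w_i\neq\Delta_i$, Lemma 1(b) gives $\mu(\mathfrak n)>\lambda$, contrary to maximality. Hence $\sigma_i=Z(\Delta_i)$ for all $i$, by (Z1). Frobenius reciprocity gives a nonzero map $W^*\to\zeta(\mathfrak m)$. Now dualize. ∎

## 4. The local–global principle at a finite place

Fix a finite place $v$, and let $\mathbb A^v$ be the adeles away from $v$. For $0\le k\le n-1$, put $U_k=Y_{n-k+1}\cdots Y_n$, with character $\psi(u)=\psi(\sum u_{i,i+1})$.

Let $f$ be a continuous left $R_n(F)$-invariant function on $R_n(\mathbb A)$ or on $G(\mathbb A)$. Put
$$f_k(g)=\int_{[U_k]}f(ug)\psi^{-1}(u)\,du,\qquad f_0=f.$$
The group $R_{n-k}$ normalizes $U_k$ and fixes its character, so $f_k$ is left $R_{n-k}(F)$-invariant. For $k\geq 1$ we have
$$f_k\equiv0\quad\Longrightarrow\quad f_{k-1}\text{ is left }Y_{n-k+1}(\mathbb A)\text{-invariant}.\tag{4}$$
Indeed, $G_{n-k}(F)$ acts transitively on the nontrivial characters of $[Y_{n-k+1}]$. The corresponding Fourier coefficients of $y\mapsto f_{k-1}(yg)$ are therefore values $f_k(\gamma g)$ with $\gamma\in G_{n-k}(F)$.

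**Lemma 3.** *Let $W$ be a space of continuous functions on $[G]$ that is a smooth representation of $G(F_v)$ under right translation. Then $\Phi^kW=0$ if and only if $f_k\equiv0$ for all $f\in W$.*

*Proof.* For $y\in G(\mathbb A^v)$, the functional $f\mapsto f_k(y)$ factors through $\Phi^kW$. Since $W$ is $G(F_v)$-stable, this proves the forward implication.

For the converse, let $X$ be any set. Let $\mathcal S(n,k,X)$ be the space of functions $f:[R_n]\times X\to\mathbb C$ such that

* $f$ is continuous in the first variable;
* $f$ is right invariant under an open subgroup of $R_n(F_v)$ that does not depend on the second variable;
* $f_k\equiv0$.

This is a smooth representation of $R_n(F_v)$. We prove by induction on $k$, for all $n>k$ and all $X$, that
$$\Phi^k\mathcal S(n,k,X)=0.\tag{5}$$

For $k=0$ the space itself is zero. For $k\ge1$, put
$$\mathcal S=\mathcal S(n,k,X),\qquad \mathcal S'=\mathcal S\big(n-1,\,k-1,\,R_n(\mathbb A^v)\times X\big).$$
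For $f\in\mathcal S$ and $p\in R_n(F_v)$, define
$$(Lf)(p):\ (q,(y,x))\longmapsto f_1(qpy,x)\qquad(q\in R_{n-1}(\mathbb A),\ y\in R_n(\mathbb A^v)).$$
This function is left $R_{n-1}(F)$-invariant. If an open subgroup $K$ fixes $f$, it is right invariant under $R_{n-1}(F_v)\cap pKp^{-1}$. Its $(k-1)$-st coefficient is $f_k(qpy,x)=0$. Hence it lies in $\mathcal S'$.

For $u\in Y_n(F_v)$ and $q_0\in R_{n-1}(F_v)$, we have
$$(Lf)(uq_0p)=\psi(u)\,q_0\cdot(Lf)(p).$$
Also, $L$ commutes with right translation by $R_n(F_v)$. So $L$ is a homomorphism $\mathcal S\to\widehat\Phi\mathcal S'$.

If $Lf=0$, then $f_1\equiv0$, so $f$ is left $Y_n(\mathbb A)$-invariant by (4). Since $Y_n$ is normal in $R_n$, the group $Y_n(F_v)$ acts trivially on $\ker L$. Thus $\Phi(\ker L)=0$. By (Z4),
$$\Phi\mathcal S\hookrightarrow\Phi\widehat\Phi\mathcal S'\cong\mathcal S'.$$
The induction hypothesis now gives (5).

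Finally, suppose $f_k\equiv0$ for all $f\in W$. Sending $f$ to $(p,y)\mapsto f(py)$ defines an $R_n(F_v)$-map
$$W\longrightarrow\mathcal S(n,k,G(\mathbb A^v)).$$
It is injective, because $G(F)G(\mathbb A^v)$ is dense in $G(\mathbb A)$ by weak approximation. Hence $\Phi^kW=0$. ∎

**Proposition 4.** *Let $T$ be a nonzero $G_n(F_v)$-map from $\zeta^*(\mathfrak m)$ to the continuous functions on $[G_n]$. Then $\mathcal W_{\mu(\mathfrak m)}$ does not vanish on the image of $T$.*

*Proof.* We use induction on $n$. Let $W$ be the image and $d=\mu(\mathfrak m)_1$. By (Z2), $W$ has the quotient $Z(\mathfrak m)$, so $\Phi^{d-1}W\ne0$ by (Z5). By Lemma 3, there is $y\in G_n(\mathbb A^v)$ such that $f\mapsto f_{d-1}(y)$ is nonzero on $W$. If $d=n$, this is the assertion.

Suppose $d<n$. Then $\Phi^dW=0$ by (Z5), so $f_d\equiv0$ for all $f\in W$. By (4), every $f_{d-1}$ is left $Y_{n-d+1}(\mathbb A)$-invariant. Define
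$$Df(h)=f_{d-1}(hy)\qquad(h\in G_{n-d}(\mathbb A)).$$
Then $D$ is a nonzero $G_{n-d}(F_v)$-map from $W$ to the continuous functions on $[G_{n-d}]$.

The map $D$ is $\psi$-equivariant under $U_{d-1}(F_v)$ and invariant under $Y_{n-d+1}(F_v)$. Therefore $DT$ factors through $\Psi\Phi^{d-1}\zeta^*(\mathfrak m)\cong\zeta^*(\mathfrak m')$. By induction, $\mathcal W_{\mu(\mathfrak m')}Df\not\equiv0$ for some $f\in W$. Since
$$(\mathcal W_{\mu(\mathfrak m')}Df)(h)=\mathcal W_{\mu(\mathfrak m)}f(hy),$$
the proposition follows. ∎

**Theorem 5.** *For every $\phi\in\mathcal A$ and every finite $v$, we have $\mathfrak p(\phi)=\mathfrak p_v(V_\phi)$. Moreover, $\mathcal W_\lambda\phi\not\equiv0$ for all $\lambda\in\mathfrak p^m(\phi)$.*

*Proof.* Let $W$ be the span of the $G(F_v)$-translates of $\phi$. It is admissible by Harish-Chandra's finiteness theorem. Being finitely generated, it has finite length. As a $G(F_v)$-module, $V_\phi$ contains $W$ and is a sum of quotients of $W$. So the two have the same constituents, and $\mathfrak p_v(V_\phi)=\mathfrak p_v(W)$.

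Suppose $\mathcal F_\lambda\phi(g)\ne0$, and let $g^v$ be the component of $g$ away from $v$. Then $f\mapsto\mathcal F_\lambda f(g^v)$ is a nonzero $(N_\lambda(F_v),\psi_\lambda)$-equivariant functional on $W$. Thus $\mathfrak p(\phi)\subset\mathfrak p_v(W)$.

Conversely, let $\lambda$ be maximal in $\mathfrak p_v(W)$. By Propositions 2 and 4, $\mathcal W_\lambda$ is nonzero on $W$. It commutes with right translations, so $\mathcal W_\lambda\phi\not\equiv0$. Now (W1) and (W2) give ${\downarrow}\lambda\subset\mathfrak p(\phi)$. ∎

## 5. The formula in terms of exponents

**Proposition 6.** *The module $V_\phi$ has a finite filtration in which each graded piece embeds in some $I(\mathfrak m)$ with $\mathfrak m\in\mathcal M(\phi)$.*

*Proof.* We prove this for every submodule $V\subset V_\phi$, by induction on its number of exponents. If there are none, then $V=0$.

*Choice of an exponent.* To an exponent $w=(\rho_1,\dots,\rho_k)$ attach the *vertices*
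$$\Big(\sum_{i\le j}d(\rho_i),\ \sum_{i\le j}d(\rho_i)e(\rho_i)\Big),\qquad 0\le j\le k.$$
Let $h_w$ be their least concave majorant on $[0,n]$. Call a vertex a *contact* if it lies on the graph of $h_w$. Choose an exponent $w$ of $V$ with $\int_0^n h_w$ maximal and, subject to this, with the most contacts.

The contacts cut $w$ into blocks $w_1,\dots,w_r$ of total degrees $n_1,\dots,n_r$. On these blocks $h_w$ is linear, with slopes $c_1\ge\dots\ge c_r$. Let $P=MN$ have type $(n_1,\dots,n_r)$. Let $\chi$ be the character by which $A_M$ acts on $w$, extended trivially over $M(\mathbb A)^1$. Then $|\chi|=\bigotimes\nu^{c_i}$.

Let $X$ be the generalized $\chi$-eigenspace of $A_M$ in $V_P$. It is a direct summand of $V_P$, and $w$ is one of its exponents.

*Square-integrability.* Any exponent $w'$ of $X$ is an exponent of $V$ whose vertices include the contacts of $w$. Hence $h_{w'}\ge h_w$. The first maximality condition gives $h_{w'}=h_w$. The second shows that all other vertices of $w'$ lie strictly below this graph.

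Write an element of $X$ as $\sum_jp_j\chi f_j$. Here the $f_j$ are $A_M$-invariant automorphic forms, and the $p_j$ are distinct monomials in the functions $\log|\det m_i|$. The degrees of the $p_j$ are bounded on $X$, because an ideal of finite codimension in the centre of the enveloping algebra kills $V$.

Constant terms and cuspidal projections commute with multiplication by the $p_j$. So the exponents of each $\chi f_j$ are exponents of $X$. The strict inequalities just obtained are then the hypothesis of (A1), and each $f_j$ is square-integrable. By (A2),
$$X\subset\bigoplus_\sigma\sigma\otimes\mathcal P,\qquad \sigma=\operatorname{Sp}(\Delta_1)\otimes\dots\otimes\operatorname{Sp}(\Delta_r),\quad c(\Delta_i)=c_i,$$
where $\mathcal P$ is the space of polynomials in the $\log|\det m_i|$ up to a fixed degree.

*The induction step.* The only exponent of $\sigma\otimes\mathcal P$ is $\Delta_1\cdots\Delta_r$. So exactly one $\sigma$ has the exponent $w$, and its multisegment $\mathfrak m$ belongs to $\mathcal M(\phi)$.

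Apply Frobenius reciprocity to $V\to V_P\to X\to\sigma\otimes\mathcal P$. This gives a map
$$V\longrightarrow\operatorname{Ind}_P^G(\sigma\otimes\mathcal P).$$
Its kernel does not have the exponent $w$, so the induction hypothesis applies to the kernel. The target has a finite filtration with graded pieces $I(\mathfrak m)$, obtained by refining the degree filtration of $\mathcal P$. Intersecting it with the image completes the proof. ∎

Let $\Delta=(\rho,\dots,\rho\nu^{b-1})$ be a global segment unramified at $v$, with $\rho_v=\chi_1\times\dots\times\chi_a$. Put
$$\Delta_v=\sum_{j=1}^a(\chi_j,\dots,\chi_j\nu^{b-1}),$$
and extend this additively to $\mathfrak m\mapsto\mathfrak m_v$. Clearly $\mu(\mathfrak m_v)=\mu(\mathfrak m)$.

By (A3), each segment of $\Delta_v$ has centre at distance less than $1/2$ from $c(\Delta)$. In particular, no two of them are linked. So $\zeta(\Delta_v)$ is irreducible and unramified, and it equals $\operatorname{Sp}(\Delta)_v$. Hence $I(\mathfrak m)_v$ has the same constituents as $\zeta(\mathfrak m_v)$, and (3) gives
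$$\mathfrak p_v(I(\mathfrak m))={\downarrow}\mu(\mathfrak m).\tag{6}$$

**Theorem 7.** *For every $\phi\in\mathcal A$, we have $\mathfrak p(\phi)=\bigcup_{\mathfrak m\in\mathcal M(\phi)}{\downarrow}\mu(\mathfrak m)$.*

*Proof.* Choose a finite place $v$ at which all letters of all exponents of $\phi$ are unramified. By Theorem 5, we may replace $\mathfrak p(\phi)$ by $\mathfrak p_v(V_\phi)$. The inclusion $\subset$ follows from Proposition 6 and (6).

Conversely, let $\Delta_1\cdots\Delta_r$ be an exponent with weakly decreasing centres, and put $\mathfrak m=\sum\Delta_i$. The constant term map factors through the Jacquet module at $v$. So the $v$-component of this exponent occurs in a Jacquet module of some $G(F_v)$-constituent $Z(\mathfrak n)$ of $V_\phi$.

Passing to the Borel subgroup, we obtain a word $w_1\cdots w_r$ of $Z(\mathfrak n)$ in which $w_i$ is an arrangement of the support of $(\Delta_i)_v$. By (Z1) and (Z2), it is a shuffle of $\mathfrak n$.

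For $\Delta\in(\Delta_i)_v$ and $\Delta'\in(\Delta_j)_v$ with $i\le j$, we have
$$c(\Delta')<c(\Delta_j)+\tfrac12\le c(\Delta_i)+\tfrac12<c(\Delta)+1.$$
Thus (2) holds, and Lemma 1(a) gives $\mu(\mathfrak n)\ge\mu(\mathfrak m)$. By (Z3), ${\downarrow}\mu(\mathfrak m)\subset\mathfrak p_v(V_\phi)$. ∎

## 6. The archimedean places

It remains to prove $\mathfrak p_\iota(V_\phi)=\mathfrak p(\phi)$. Let $v$ be the place defined by $\iota$, and put $J=\operatorname{Ann}_{U(\mathfrak g_\iota)}V_\phi$.

**Upper bound.** We use two known facts.

* If $\Delta$ consists of $b$ letters of degree $a$, then $\operatorname{Sp}(\Delta)_v$ is a subquotient of a product of $a$ characters of $G_b(F_v)$. Indeed, it is a product of characters of $G_b(F_v)$ and, for real $v$, twisted Speh representations of $G_{2b}(\mathbb R)$ [MW2, Part I]. Each of the latter is a subquotient of a product of two characters of $G_b(\mathbb R)$; see [SS] and [GoS, §4].
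* Consider a representation induced from a character of a parabolic subgroup whose block sizes form the transpose of $\mu$. The associated variety of its annihilator lies in the closure of the Richardson orbit, which has Jordan type $\mu$ [BB].

Together they give $\mathfrak p_\iota(I(\mathfrak m))\subset{\downarrow}\mu(\mathfrak m)$. By Proposition 6, $J$ contains a finite product of annihilators of modules $I(\mathfrak m)$ with $\mathfrak m\in\mathcal M(\phi)$. Its associated variety therefore lies in the union of theirs. Theorem 7 now gives $\mathfrak p_\iota(V_\phi)\subset\mathfrak p(\phi)$.

**Lower bound** (compare [M]). Let $\lambda\in\mathfrak p^m(\phi)$, and put $\ell(f)=\mathcal W_\lambda f(1)$. By Theorem 5, some right translate $f$ of $\phi$ has $\ell(f)\ne0$. The two-sided ideal $J$ is stable under conjugation by $\mathrm{GL}_n(\mathbb C)$, so $Jf=0$.

For strictly upper triangular $X\in\mathfrak g_\iota$ we have $\ell\circ X=\eta(X)\ell$, where $\eta$ is the differential of $\theta_\lambda$. Extend $\eta$ by zero on the lower triangular matrices, including the diagonal. Then $\eta\in\mathfrak g_\iota^*$ is nilpotent of type $\lambda$.

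Give the matrix unit $E_{ij}$ height $j-i$. The ideal $J$ is graded by height. Suppose $\eta$ is not in its associated variety. Then some $u\in J$, of order $k$ say, has principal symbol $p$ with $p(\eta)\ne0$. Only monomials in the $E_{i,i+1}$ contribute to $p(\eta)$. So we may assume that $u$ is homogeneous of height $k$.

Expand $u$ in a Poincaré–Birkhoff–Witt basis with the strictly upper triangular factors on the left. A monomial containing some $E_{ij}$ with $j-i\ge2$ contributes zero to $\ell(uf)$. Any other monomial of height $k$ and order at most $k$ is a product of exactly $k$ factors $E_{i,i+1}$. Hence
$$0=\ell(uf)=p(\eta)\,\ell(f),$$
a contradiction. Thus $\lambda\in\mathfrak p_\iota(V_\phi)$. The associated variety is closed and conjugation-invariant, so ${\downarrow}\lambda\subset\mathfrak p_\iota(V_\phi)$.

Together with Theorems 5 and 7, this proves Theorem A. ∎

## 7. Proofs of Theorems B and C

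By construction, $r_I(\mathfrak m_S)$ is the least multiplicity in $S$ of a letter of $I$. This is an upper bound for $r_I(\mathfrak m)$ whenever $\mathfrak m$ has support $S$. By (1),
$$\mu(\mathfrak m)\ge\mu(\mathfrak m_S),\quad\text{with equality only if }\mathfrak m=\mathfrak m_S.\tag{7}$$

**Proof of C(1).** If $V\cong\Pi_s$, then Theorem 5 and (6) give $\mathfrak p(V)={\downarrow}\mu$.

For $\operatorname{Re}t\gg0$, the Eisenstein series converge and embed $\Pi_{s+tz}$ in $\mathcal A$. So the meromorphic functions $t\mapsto\mathcal F_\lambda E(f,s+tz)(g)$ vanish identically for all $f$ and $g$ exactly when $\lambda\not\le\mu$. Since $[N_\lambda]$ is compact, $\mathcal F_\lambda$ commutes with taking Laurent coefficients. Hence $\mathfrak p(\mathcal E_s)={\downarrow}\mu$. ∎

At almost all places, an element of $\mathcal E_s$ is a generalized Hecke eigenvector with parameter $S_v$. The same holds in any submodule isomorphic to a subquotient of $\Pi_s$. By (A4), all these forms have cuspidal support $S$.

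**Proof of B(1).** Let $\phi\ne0$ have cuspidal support $S$. The set $\mathcal M(\phi)$ is nonempty by Proposition 6, and its members have support $S$. By Theorem 7, $\mathfrak p^m(\phi)$ is an antichain of the stated kind. By (7), $\mu(\mathfrak m_S)\in\mathfrak p(\phi)$.

Conversely, let $\mathfrak m_1,\dots,\mathfrak m_k$ have support $S$ and pairwise incomparable partitions. By C(1), there are forms $\phi_i$ with cuspidal support $S$ and $\mathfrak p(\phi_i)={\downarrow}\mu(\mathfrak m_i)$. Put $\phi=\sum\phi_i$. Then $\mathfrak p(\phi)\subset\bigcup_i{\downarrow}\mu(\mathfrak m_i)$, and
$$\mathcal F_{\mu(\mathfrak m_i)}\phi=\mathcal F_{\mu(\mathfrak m_i)}\phi_i\not\equiv0.$$
So $\mathfrak p^m(\phi)$ is the given antichain. ∎

**Proof of B(2).** By Proposition 6, $\pi$ embeds in some $I(\mathfrak m)$. It therefore has cuspidal support $S=\operatorname{supp}\mathfrak m$.

For almost all $v$, the representation $\pi_v$ is the unramified representation with parameter $S_v$. It is thus the unramified constituent of $I(\mathfrak m_S)_v$. By (6) and Theorem 5, $\mathfrak p(\pi)\subset{\downarrow}\mu(\mathfrak m_S)$. Part B(1) gives $\mu(\mathfrak m_S)\in\mathfrak p(\pi)$. The local assertion follows from Theorem A. ∎

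**Proof of C(2) and C(3).** If no two segments are linked, then $\mathfrak m=\mathfrak m_S$. For $\phi$ as in C(2), we have $\mathfrak p(\phi)\subset{\downarrow}\mu$, by C(1) or by (6) and Theorem 5. Also $\mu\in\mathfrak p(\phi)$ by B(1).

If two segments are linked, then $\mathfrak m\ne\mathfrak m_S$, and C(3) follows from B(2) and (7). ∎

## 8. Examples

1. Take two linked segments of lengths $b_1,b_2$, with letters of degree $a$ and with $i$ letters in common. Then $\mathfrak m_S$ consists of their union and their intersection, so
$$\mu(\mathfrak m_S)=[(2a)^i\,a^{\,b_1+b_2-2i}].$$
This agrees with the orbit found for the residues in [Zh, GS]. Theorem B(2) gives the orbit of every irreducible space of residues, for any number of Speh factors and at any point.

2. Let $\chi$ be a nontrivial quadratic Hecke character, and let $S=\{1,\chi\nu\}$. There is only one multisegment with support $S$, so every nonzero form with this support is generic. However, the unramified representation with parameter $S_v$ is one-dimensional whenever $\chi_v=1$. By Theorem A, no irreducible submodule of $\mathcal A$ has support $S$. Thus Theorem A covers forms that no statement about irreducible submodules can reach.
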